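# Integral period relations on quaternionic Shimura varieties at split primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the integral factorization of quaternionic Petersson norms conjectured by Ichino and Prasanna, for Hilbert newforms of parallel weight two and trivial character, at primes that split completely in the base field and satisfy explicit conditions on the Galois representation. The degree of the field and the dimensions of the Shimura varieties are arbitrary. The proof shows that the relevant ratios of complex Petersson norms equal their crystalline analogues.

## Introduction

In this paper we study how the Petersson norm of a Hilbert modular form changes under the Jacquet–Langlands correspondence. Shimura [Sh] conjectured that, up to algebraic numbers, these norms are products of invariants attached to the real places of the base field. Harris [Ha2] proved this under a local hypothesis, and his result was extended by Yoshida [Y] and, for unitary groups, by Lin [Lin]. Ichino and Prasanna [IP1] conjectured that the factorization holds up to units. Two kinds of results in this direction were known.

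1. For elliptic curves one can compare the degrees of parametrizations by different Shimura curves. This is the work of Ribet–Takahashi [RT], extended in [BKM] and [Mo].
2. Over $\mathbb Q$, Prasanna [P] proved that the ratio of two Petersson norms is integral outside an explicit set of primes.

Both concern the ramification of the quaternion algebra at finite places. The factorization over the real places lies deeper, since it compares Shimura varieties of different dimensions. The Tate conjecture predicts algebraic cycles that would explain it, but these are not known to exist. We shall prove the integral factorization without constructing cycles.

Let $F$ be a totally real field of degree $d\ge2$, with Galois closure $\tilde F\subset\mathbb C$ and set of real places $\Sigma_\infty$. Let $\Pi$ be a cuspidal automorphic representation of $\mathrm{PGL}_2(\mathbb A_F)$ of parallel weight two and square-free conductor $\mathfrak N$, without complex multiplication. Write $a_v$ for its Hecke eigenvalues, and $\Sigma_\Pi$ for the set of places dividing $\infty\mathfrak N$. We call a quaternion algebra $B$ over $F$ *admissible* if its ramification set $\Sigma_B$ lies in $\Sigma_\Pi$, and we put $\Sigma_{B,\infty}=\Sigma_B\cap\Sigma_\infty$.

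Let $q_B$ be the Petersson norm of the integrally normalized transfer of $\Pi$ to $B^\times$, as defined in [IP1, §1.4]. For $B=\mathrm M_2(F)$ it equals the completed adjoint $L$-value $\Lambda=\Lambda(1,\Pi,\mathrm{ad})$. Set $N(\Pi)=2h_FD_F\mathrm N\mathfrak N$.

**Conjecture A** ([IP1]). *There are constants $c_v$, $v\in\Sigma_\Pi$, integral when $v$ is finite, such that for every admissible $B$*
$$q_B=\frac{\Lambda}{\prod_{v\in\Sigma_B}c_v}$$
*up to algebraic units, after inverting $N(\Pi)$.*

Conjecture B of [IP1] predicts that $c_v$ measures level lowering at a finite place $v$. Conjecture C predicts that, for an elliptic curve, $c_v$ is a Néron period at a real place $v$.

We work at one prime at a time. By a *split prime* we mean an odd prime $p\nmid\mathrm N\mathfrak N$ that splits completely in $F$, together with an isomorphism $\iota:\mathbb C\simeq\overline{\mathbb Q}_p$. We write $x\sim y$ if $x/y$ is algebraic and $\iota(x/y)$ is a unit. Let $\rho$ be the $p$-adic Galois representation attached to $\Pi$ and $\iota$. Each $\tau\in\Sigma_\infty$ embeds $F$ in $\tilde F$, and so gives a representation $\rho_\tau$ of $G_{\tilde F}$.

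Call a split prime *indecomposable* if $\rho|_{G_{F_\mathfrak p}}$ is indecomposable for every $\mathfrak p\mid p$. Call it *regular* if, in addition, $a_\mathfrak p\neq0$ for every $\mathfrak p\mid p$. Our hypotheses on a split prime $p$ are:

- **(a)** $p\nmid N(\Pi)$ and $p>2d+1$.
- **(b)** $\bar\rho$ has non-solvable image, and $\bigotimes_\tau\bar\rho_\tau$ is absolutely irreducible.
- **(c)** $p$ is indecomposable, and some split prime, for example $p$ itself, is regular.

Let $\eta_B$ be the cohomological congruence number of $\Pi$ on the Shimura variety of $B$ (see §1.3), and put $\eta=\eta_{\mathrm M_2(F)}$.

**Theorem 1.** *Assume (a), (b) and (c). There are constants $c_\tau\in\mathbb C^\times$, $\tau\in\Sigma_\infty$, such that for every admissible $B$*
$$q_B\sim\frac{\eta_B}{\eta}\cdot\frac{\Lambda}{\prod_{\tau\in\Sigma_{B,\infty}}c_\tau}.$$
*If $\bar\rho$ is ramified at every prime dividing $\mathfrak N$, then $\eta_B\sim\eta$. In that case Conjecture A holds at $\iota$, with $c_v=1$ at the finite places, as Conjecture B predicts.*

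**Theorem 2.** *Assume (a) and (b). Suppose that $\mathfrak N\neq1$ and that $\Pi$ corresponds to an elliptic curve $A$ over $F$. Let $\omega_A$ be a differential on $A$ that is minimal at the primes above $p$. Then Conjecture C holds at $\iota$:*
$$c_\tau\sim\frac1{(2\pi i)^2}\int_{A\otimes_\tau\mathbb C}\omega_A\wedge\bar\omega_A,\qquad\text{and moreover}\qquad\Lambda\sim\eta\prod_{\tau\in\Sigma_\infty}c_\tau .$$

Thus the congruence period $\Lambda/\eta$ is the product of the Néron periods. Formulas of Birch–Swinnerton-Dyer type over totally real fields, such as that of [Li], have been stated with a congruence period for lack of such a comparison.

**Remark 1.** Hypothesis (c) is automatic for an elliptic curve without complex multiplication. The local representation is irreducible at supersingular primes and indecomposable at ordinary ones [Se1, IV, A.2.4], and the supersingular primes have density zero. See [Hi] and [Z] for indecomposability for more general $\Pi$. If the conjugates of the curve are pairwise non-isogenous over $\overline{\mathbb Q}$, then (b) holds for almost all $p$, by [Se2] and Faltings' isogeny theorem.

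**Remark 2.** An algebraic period ratio is a unit at almost all primes, but algebraicity does not say at which ones. Theorem 1 gives a criterion in terms of $\rho$. We do not treat other weights, nontrivial characters, or primes that do not split completely. We also do not compute $\eta_B/\eta$ at level-lowering primes.

We now describe the method. Let $\omega_B$ be the holomorphic top form attached to $\Pi$ on the Shimura variety $X_B$, and let $\phi$ be the crystalline Frobenius. We compare
$$Q_\infty(B)=\langle\omega_B,\bar\omega_B\rangle\in\mathbb C\qquad\text{and}\qquad Q_p(B)=\langle\omega_B,\phi\,\omega_B\rangle\in\overline{\mathbb Q}_p .$$
Call a family of integers $(n_B)$ *balanced* if $\sum_Bn_B=0$ and $\sum_{B:\,\tau\in\Sigma_B}n_B=0$ for every real place $\tau$.

**Theorem 3.** *Let $p$ be a split prime satisfying (c). For every balanced family, up to a root of unity,*
$$\iota\Big(\prod_BQ_\infty(B)^{n_B}\Big)=\prod_BQ_p(B)^{n_B}.$$

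The valuation of the right side is computed by Fontaine–Laffaille theory, and this gives Theorem 1.

To prove Theorem 3 we treat one real place $\tau$ at a time. We use cohomology that is de Rham in the direction $\tau$ and coherent in all other directions. It carries a partial complex conjugation and a partial Frobenius, and its $\Pi$-part is two-dimensional whatever the dimension of $X_B$. A theta series identifies this plane for $X_B$ with the one for the Hilbert modular variety, compatibly with conjugation. The theta series extends to a Shimura variety for a unitary group in four variables. A vanishing theorem on that variety forces the identification to be compatible with Frobenius as well.

The use of this larger variety comes from [IP2], where Ichino and Prasanna construct Hodge classes for two algebras with the same ramification at infinity. The new point is that one can give up the Hodge class and keep only the structure at $\tau$. This allows the ramification at infinity to change. The partial filtrations are those of Nekovář–Scholl [NS]. Loeffler and Zerbes [LZ] proved their compatibility with partial Frobenius under slope conditions; we need it without these, and prove it by a different method. Partial de Rham cohomology also appears in [Ji]. Our use of Fontaine–Laffaille theory follows Dimitrov [Dim].

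In Section 1 we define the periods and compute the valuation of $Q_p(B)$. Section 2 constructs the partial Frobenius operators. Section 3 contains the comparison between $X_B$ and the Hilbert modular variety, and the three theorems are deduced in Section 4.

## 1. Quaternionic Shimura varieties and their periods

### 1.1. Setup

Let $B$ be admissible. Put $S=S_B=\Sigma_\infty\smallsetminus\Sigma_B$ and $s=|S|$. Let $X_B$ be the Shimura variety of $PB^\times=B^\times/F^\times$, with level $K$ given by an Eichler order of reduced discriminant $\mathfrak N$:
$$X_B(\mathbb C)=PB^\times\backslash(\mathbb C\smallsetminus\mathbb R)^S\times PB^\times(\mathbb A_f)/K .$$
It has a canonical model over $\tilde F$. At a split prime, $\iota$ gives a smooth model over $\mathbb Z_p$ and a bijection $\tau\mapsto\mathfrak p_\tau$ between $\Sigma_\infty$ and the primes above $p$.

We treat $X_B$ as an orbifold, so cohomology means invariants in the cohomology of a neat cover. Under (a) the covering group can be taken of order prime to $p$: use the Shimura variety of $B^\times$ with principal level at a large prime $v$ such that $\mathrm Nv\not\equiv0,\pm1\pmod p$.

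On noncompact varieties we use smooth toroidal compactifications with boundary $\partial$. Differentials have logarithmic poles, bundles are canonically extended, and de Rham complexes are twisted by $\mathcal O(-\partial)$.

### 1.2. De Rham cohomology

We have $\Omega^1=\bigoplus_{\sigma\in S}\Omega_\sigma$. Put $\Omega_I=\bigotimes_{\sigma\in I}\Omega_\sigma$. Let $w_\sigma$ be the involution $x_\sigma\mapsto\bar x_\sigma$ of $X_B(\mathbb C)$.

Let $\omega=\omega_B$ be a nonzero holomorphic $s$-form in the $\Pi$-eigenspace. The Hecke field is totally real, so we can take $\omega$ rational over a totally real number field and primitive in the integral structure at $p$. For $J\subset S$ set
$$\omega^J=\Big(\prod_{\sigma\in J}w_\sigma^*\Big)\omega .$$
The $\Pi$-part of $H^q(X_B,\Omega_{S\smallsetminus J}(-\partial))$ is spanned by $\omega^J$ if $q=|J|$, and is zero otherwise. The same holds without the twist by $-\partial$ ([Ha1]; compare [LZ, §3]). Hence the $\omega^J$ form a basis of the $\Pi$-part $H_B$ of de Rham cohomology.

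Let $\mathrm{Fil}_\sigma$ be the ideal of the de Rham complex generated by $\Omega_\sigma$. It is a subcomplex, and
$$\mathrm{Fil}_\sigma H_B=\mathrm{span}\{\omega^J:\sigma\notin J\}.\tag{1.1}$$

Let $\langle x,y\rangle=(2\pi i)^{-s}\int x\wedge y$ be the algebraic Poincaré pairing. Complex conjugation on the canonical model is $\prod_{\sigma\in S}w_\sigma$ [MS], so $\omega^S=\bar\omega$. Therefore
$$\langle\omega^I,\omega^J\rangle=\begin{cases}\pm Q_\infty(B)&\text{if }S=I\sqcup J,\\0&\text{otherwise.}\end{cases}\tag{1.2}$$
In particular $\gamma(B):=\iota^{-1}(Q_p(B))/Q_\infty(B)$ is the coefficient of $\omega^S$ in $\phi\,\omega$.

The Kodaira–Spencer isomorphism identifies the weight two bundle of [IP1] with $\Omega^s$, integrally. Under (a), the Shimura variety used there covers $X_B$ with degree prime to $p$. With the normalization of [IP1, Remark 3], this gives
$$q_B\sim(2\pi i)^{-s}Q_\infty(B),\qquad q_{\mathrm M_2(F)}\sim\Lambda.\tag{1.3}$$

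### 1.3. The crystalline period

Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension $L$ of $\mathbb Q_p$. Let $T_B$ be the $\Pi$-eigenlattice in $H^s_{\mathrm{et}}(X_{B,\overline{\mathbb Q}},\mathcal O)$ modulo torsion. We define $\eta_B$ to be a rational power of $p$ whose valuation is the least valuation taken by the cup product on $T_B\times T_B$.

Normalize $\rho$ so that its determinant is the inverse of the cyclotomic character. By Nekovář's theorem [Ne, §5], which includes semisimplicity,
$$T_B\otimes L\simeq\bigotimes_{\tau\in S}\rho_\tau\qquad\text{as representations of }G_{\tilde F}.\tag{1.4}$$

**Proposition 1.1.** *Let $p$ be an indecomposable split prime.*

1. *We have $Q_p(B)\neq0$.*
2. *If (a) and (b) hold, there are $m_\tau\in\mathbb Q$, independent of $B$, such that $\operatorname{ord}_pQ_p(B)=\operatorname{ord}_p\eta_B+\sum_{\tau\in S}m_\tau$.*

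*Proof.* By (1.4) and the crystalline comparison theorem, $H_B$ is the tensor product of the filtered Frobenius modules $D_{\mathrm{cris}}(\rho|_{G_{F_{\mathfrak p_\tau}}})$ for $\tau\in S$. The form $\omega$ corresponds to $\bigotimes\omega_\tau$, where $\omega_\tau$ spans $\mathrm{Fil}^1$.

Suppose $\omega_\tau$ is an eigenvector of Frobenius. Weak admissibility and the integrality of $a_{\mathfrak p_\tau}$ force its slope to be one. The unit root line is then a complementary subobject, contrary to indecomposability. So $\omega_\tau\wedge\phi\,\omega_\tau\neq0$ for every $\tau$. Hence $\phi\,\omega\notin\mathrm{Fil}^1H_B=\omega^\perp$, which proves (1).

For (2), choose stable lattices $T_\tau$ in the $\rho_\tau$. By (b), the representation (1.4) is residually absolutely irreducible. We may therefore scale the isomorphism so that $T_B=\bigotimes T_\tau$. By Schur's lemma the cup product is, up to a unit, $\eta_B$ times the product of the determinant pairings.

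We use Faltings' integral comparison theorem [Fa, Theorem 5.3]. For a smooth proper $\mathbb Z_p$-scheme with a relative normal crossings divisor, it says that logarithmic de Rham cohomology in degree at most $p-2$ is the Fontaine–Laffaille module of the étale cohomology. In this range of weights the Fontaine–Laffaille functor is exact and respects tensor products.

So the de Rham lattice in $H_B$ is $\bigotimes M_\tau$, where $M_\tau$ corresponds to $T_\tau$. As $\omega$ is primitive, we may take $\omega_\tau$ to generate $\mathrm{Fil}^1M_\tau$. Let $m_\tau$ be the valuation of $\omega_\tau\wedge\phi\,\omega_\tau$ in $\wedge^2M_\tau$. The comparison isomorphism respects cup products, and (2) follows. ∎

## 2. Partial Frobenius operators

### 2.1. Unitary Shimura varieties

Let $P$ be the product of the one or two split primes that occur in (c). Let $E/F$ be a CM extension in which all primes above $P$ split, and fix a CM type. Let $\mathbf V$ be a hermitian space over $E$ of dimension $2$ or $4$, with a self-dual lattice at $P$.

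Let $\mathcal M(\mathbf V)$ be the moduli space of abelian schemes $\mathcal A$, up to prime-to-$P$ isogeny, equipped with:

- an action of $\mathcal O_E$ of the signature prescribed by $\mathbf V$ and the CM type;
- a compatible prime-to-$P$ polarization;
- a neat level structure away from $P$, with multiplier allowed in $(\mathbb A^P_{F,f})^\times$.

This is a disjoint union of smooth PEL moduli spaces, and we compactify it as in [La]. Its cohomology is the direct sum over the components.

Suppose $E\subset B$, and view $B$ as a hermitian plane as in [IP1, §2.2]. Then $\mathrm{PGU}(B)=PB^\times$. The integral model of $X_B$ is the quotient of $\mathcal M(B)$ by the level group, the center, and the rescaling of polarizations by totally positive $P$-adic units of $F$ (see [TX, §3] and [Ne, Appendix]).

For $\sigma\in\Sigma_\infty$, let $\mathcal H_\sigma$ be the eigenspace in $H^1_{\mathrm{dR}}(\mathcal A)$ for the element of the CM type above $\sigma$. Let $\mathcal F_\sigma\subset\mathcal H_\sigma$ be its Hodge filtration. The Kodaira–Spencer map gives
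$$\Omega^1=\bigoplus_\sigma\Omega_\sigma,\qquad\Omega_\sigma\simeq\mathcal F_\sigma\otimes(\mathcal H_\sigma/\mathcal F_\sigma)^\vee.\tag{2.1}$$

Fix $\tau\in\Sigma_\infty$. A *$\tau$-bundle* is a bundle $\mathcal E$ obtained by tensor operations from $\mathcal H_\tau$ and from the $\mathcal F_\sigma$ and $\mathcal H_\sigma/\mathcal F_\sigma$ with $\sigma\neq\tau$. The Gauss–Manin connection induces an integrable partial connection $\mathcal E\to\mathcal E\otimes\Omega_\tau$. Over $\mathbb C$, set
$$H^i_\tau(\mathcal M,\mathcal E)=\mathbb H^i\big(\mathcal E(-\partial)\otimes\wedge^\bullet\Omega_\tau\big).$$
The same definitions apply to a product of two such moduli spaces.

### 2.2. The construction

Let $p\mid P$. On the special fiber at $p$, let $\mathrm{Fr}_\tau$ send $\mathcal A$ to its quotient by the $\mathfrak p_\tau$-part of the kernel of Frobenius. The polarization is descended after multiplying it by a totally positive element that is a uniformizer at $\mathfrak p_\tau$ and a unit at the other primes above $P$.

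**Proposition 2.1.** *The crystalline pullback $\phi_\tau$ by $\mathrm{Fr}_\tau$ is defined in the derived category of complexes filtered by all the $\mathrm{Fil}_\sigma$, $\sigma\neq\tau$. For every $\tau$-bundle $\mathcal E$ there is also an operator $\phi_\tau$ on $H^i_\tau(\mathcal M,\mathcal E)$, and the two constructions agree on the graded pieces of the de Rham complex.*

*These operators are compatible with Hecke operators away from $P$, with products, and with pullback along $(\mathcal A_1,\mathcal A_2)\mapsto\mathcal A_1\times\mathcal A_2$. If $h$ is a horizontal map of $\tau$-bundles, there is another such map $\phi_\tau(h)$ with $\phi_\tau(h(x))=\phi_\tau(h)(\phi_\tau x)$.*

*Proof.* Let $Z$ be the $p$-adic completion of the compactification, with its logarithmic structure. By the universal property [La, Theorem 6.4.1.1], $\mathrm{Fr}_\tau$ extends to the special fiber of $Z$ once the cone decomposition on the source is refined. Refinement does not change the cohomology groups in question.

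The $\mathcal H_\sigma$ are logarithmic crystals, functorial in the semi-abelian scheme [MP, §1.3]. The isogeny defining $\mathrm{Fr}_\tau$ therefore gives maps $u_\sigma:\mathrm{Fr}_\tau^*\mathcal H_\sigma\to\mathcal H_\sigma$. The map $u_\tau$ is an isogeny. For $\sigma\neq\tau$, the map $u_\sigma$ is an isomorphism respecting the Hodge filtrations modulo $p$.

*Local lifts.* Call a local lift $f$ of $\mathrm{Fr}_\tau$ *adapted* if $u_\sigma(f^*\mathcal F_\sigma)=\mathcal F_\sigma$ for every $\sigma\neq\tau$. On an affine open set, the extensions of a lift modulo $p^n$ to one modulo $p^{n+1}$ form a torsor under the sections of $\bigoplus_\sigma\mathrm{Fr}_\tau^*\Omega_\sigma^\vee$. By (2.1), the summand indexed by $\sigma$ acts simply transitively on the possible positions of $f^*\mathcal F_\sigma$ and does not move the other filtrations. So adapted lifts exist, by induction on $n$.

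*Neighborhoods of the diagonal.* Let $U_0,\dots,U_m$ be affine open sets of $Z$, with intersection $U$. Let $D$ be the logarithmic divided power envelope of $U$ in $\prod U_i$, completed for $p$ and for the divided power filtration. The pullbacks $\mathrm{pr}_i^*\mathcal H_\sigma$ to $D$ are canonically identified. Let $D_\tau\subset D$ be cut out by the divided power ideal generated by the equations
$$\mathrm{pr}_i^*\mathcal F_\sigma=\mathrm{pr}_0^*\mathcal F_\sigma\qquad(1\le i\le m,\ \sigma\neq\tau).$$
By (2.1), the matrix entries of the maps $\mathrm{pr}_i^*\mathcal F_\sigma\to\mathrm{pr}_0^*(\mathcal H_\sigma/\mathcal F_\sigma)$, for all $i\geq1$ and all $\sigma$, are local divided power coordinates on $D$ over $U$. Thus $\mathcal O_{D_\tau}$ is locally a divided power series ring over $\mathcal O_U$, in the coordinates with $\sigma=\tau$.

For $\sigma\neq\tau$, the space $D_\tau$ carries a single filtered bundle with connection $(\mathcal H_\sigma,\mathcal F_\sigma)$. The image of its Kodaira–Spencer map is $\mathrm{pr}_i^*\Omega_\sigma$ for each $i$. So $\mathrm{Fil}_\sigma$ is canonically defined on the de Rham complex of $D_\tau$. The bundle $\mathcal E$ is also canonically defined on $D_\tau$, and has a de Rham complex modulo these ideals $\mathrm{Fil}_\sigma$. Integration in the new coordinates preserves each $\mathrm{Fil}_\sigma$. By the divided power Poincaré lemma, restriction from $D_\tau$ to $U$ is therefore a filtered quasi-isomorphism, and likewise with coefficients in $\mathcal E$.

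*Gluing.* Choose affine covers $(U_i')$ and $(U_i)$ of source and target, with adapted lifts $f_i:U_i'\to U_i$. By the previous step, the Čech complex formed from the spaces $D_\tau$ computes the filtered de Rham cohomology. Since $p>2$, each tuple $(f_{i_0},\dots,f_{i_m})$ factors through $D$. Since the lifts are adapted, it factors through $D_\tau$. Pullback along these tuples maps this Čech complex to the Čech–de Rham complex of $(U_i')$, and computes the crystalline pullback.

An adapted lift carries $\Omega_\sigma$ to $\Omega_\sigma$ for $\sigma\neq\tau$, compatibly with $u_\sigma$ and (2.1). So this map is filtered. Composing pullback with the map $f_i^*\mathcal E[1/p]\to\mathcal E[1/p]$ induced by the $u_\sigma$ defines $\phi_\tau$ on $H_\tau^i(\mathcal M,\mathcal E)$. It agrees with the map on graded pieces. In degree zero and without the twist by $-\partial$, the same recipe defines $\phi_\tau(h)$.

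Two systems of adapted lifts give the same map, as one sees by taking the union of the two covers. The stated compatibilities follow, since in each case both sides are computed by adapted lifts of the same morphism. ∎

### 2.3. The quaternionic case

The $\mathrm{Fr}_\tau$ descend to commuting endomorphisms of the special fiber of $X_B$. They are trivial for $\tau\notin S$, and their product is Frobenius. For $\tau\in S$, the map $\mathrm{Fr}_\tau$ has degree $p$, and the Hecke correspondence at $\mathfrak p_\tau$ reduces to the sum of its graph and the transposed graph [Ne, Appendix]. So on $H_B$
$$\phi=\prod_{\tau\in S}\phi_\tau,\qquad\phi_\tau+{}^t\phi_\tau=a_{\mathfrak p_\tau},\qquad{}^t\phi_\tau\,\phi_\tau=p.\tag{2.2}$$

Let $\tau\in S$ and $J\subset S\smallsetminus\{\tau\}$. By Proposition 2.1 and (1.1), $\phi_\tau\omega^J$ is a combination of the $\omega^I$ with $I\subset J\cup\{\tau\}$. Let $r_\tau(B,J)$ be the coefficient of $\omega^{J\cup\{\tau\}}$.

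**Lemma 2.2.** *Let $p$ be an indecomposable split prime.*

1. *If $J=\{\tau_1,\dots,\tau_k\}\subset S$, the coefficient of $\omega^J$ in $\big(\prod_{\tau\in J}\phi_\tau\big)\omega$ is $\prod_ir_{\tau_i}(B,\{\tau_1,\dots,\tau_{i-1}\})$.*
2. *Every $r_\tau(B,J)$ is nonzero.*
3. *If $S=J\sqcup J'\sqcup\{\tau\}$, then $r_\tau(B,J)=\pm r_\tau(B,J')$.*

*Proof.* Part (1) follows by induction from the triangularity just noted. For $J=S$ the coefficient is $\gamma(B)$, which is nonzero by Proposition 1.1. The ordering of $S$ is arbitrary, so (2) follows. For (3), we have $\langle\omega^J,\omega^{J'}\rangle=0$, so (2.2) gives $\langle\phi_\tau\omega^J,\omega^{J'}\rangle=-\langle\omega^J,\phi_\tau\omega^{J'}\rangle$. Now apply (1.2). ∎

Let $\mathbf D_\tau(B,J)$ be the $\Pi$-part of $H^*_\tau(X_B,\Omega_{S\smallsetminus(J\cup\{\tau\})})$. It is concentrated in degree $|J|+1$ and is a subquotient of $H_B$. It has the basis
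$$e=\omega^J,\qquad\bar e=\omega^{J\cup\{\tau\}},$$
whose members are exchanged by $w_\tau$. The coefficient of $\bar e$ in $\phi_\tau e$ is $r_\tau(B,J)$. At an indecomposable prime, $\phi_\tau$ is therefore not a scalar on this plane. By (2.2) it has trace $a_{\mathfrak p_\tau}$ and determinant $p$.

## 3. The key construction

Fix an admissible division algebra $B$ and a partition $S=J_1\sqcup J_2\sqcup\{\tau\}$. Put
$$\mathbf D_1=\mathbf D_\tau(B,J_1),\qquad\mathbf D_2=\mathbf D_\tau(\mathrm M_2(F),J_2),$$
with bases $e_i,\bar e_i$ as above. The purpose of this section is to prove the following.

**Proposition 3.1.** *If $p$ satisfies (c), then $r_\tau(B,J_1)=\pm r_\tau(\mathrm M_2(F),J_2)$.*

### 3.1. Setup

Choose $E\subset B$ as in §2.1. Let $V_1=B$ and $V_2=\mathrm M_2(F)$, viewed as hermitian planes over $E$, and put $\mathbf V=V_1\oplus V_2$. Its signature is $(2,2)$ at the places in $S$ and $(3,1)$ at the other real places. The CM type will be chosen in §3.3.

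Let $\mathcal Y=\mathcal M(\mathbf V)$. Let $\mathcal X\subset\mathcal M(V_1)\times\mathcal M(V_2)$ be the open and closed subscheme where the two multipliers agree. We have maps
$$X_B\times X_{\mathrm M_2(F)}\longleftarrow\mathcal X\longrightarrow\mathcal Y$$
that commute with $\mathrm{Fr}_\tau$. On $\mathcal X$ we have $\mathcal H_\sigma=\mathcal H_{1,\sigma}\oplus\mathcal H_{2,\sigma}$.

For $\sigma\notin S$, one graded piece of $\mathcal H_\sigma$ on $\mathcal Y$ is a line bundle. Let $\mathcal W_\sigma$ be its square if that piece is $\mathcal F_\sigma$, and its inverse square otherwise. On each complex component of $\mathcal X$, it restricts to the bundle $\Omega_\sigma$ of the second factor. Define $\tau$-bundles on $\mathcal Y$ by
$$\mathcal W=\bigotimes_{\sigma\in S\smallsetminus\{\tau\}}\Omega_\sigma\otimes\bigotimes_{\sigma\notin S}\mathcal W_\sigma,\qquad\mathcal E=\wedge^2\mathcal H_\tau\otimes\mathcal W.$$
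On the product, put $\mathcal K=\Omega_{J_2}\boxtimes\Omega_{J_1\cup\Sigma_{B,\infty}}$. The $\Pi\boxtimes\Pi$-part of $H_\tau^{s+1}(X_B\times X_{\mathrm M_2(F)},\mathcal K)$ is $\mathbf D_1\otimes\mathbf D_2$.

Starting from a class $x\in H^{s+1}_\tau(\mathcal Y,\mathcal E)$ at any level prime to $P$, perform the following operations:

1. Restrict to $\mathcal X$ and project $\wedge^2\mathcal H_\tau$ onto $\wedge^2\mathcal H_{1,\tau}$.
2. Apply any horizontal map $h:\wedge^2\mathcal H_{1,\tau}\otimes\mathcal W\to\mathcal K$.
3. Take the trace to $X_B\times X_{\mathrm M_2(F)}$, allowing any Hecke translation away from $P$, and project to $\mathbf D_1\otimes\mathbf D_2$.

Let $N\subset\mathbf D_1\otimes\mathbf D_2$ be the span of all the resulting classes. Its definition takes place over $\mathbb C$. By Proposition 2.1, it is stable under $\phi_\tau\otimes\phi_\tau$ for each prime dividing $P$.

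### 3.2. A vanishing result

We use two theorems of Harris on an automorphic bundle $\mathcal V$. The Dolbeault complex of rapidly decreasing forms resolves $\mathcal V(-\partial)$ [Ha1, §2]. Every class in the image of $H^q(\mathcal V(-\partial))\to H^q(\mathcal V)$ is represented by a square-integrable harmonic form [Ha1, Theorem 5.3].

**Lemma 3.2.** *The coefficient of $\bar e_1\otimes\bar e_2$ vanishes on $N$.*

*Proof.* Give the complex $\mathcal E\otimes\wedge^\bullet\Omega_\tau$ its Hodge filtration at $\tau$. Its graded piece of degree $0$ is $\mathcal L\otimes\mathcal W$, where $\mathcal L=\det(\mathcal H_\tau/\mathcal F_\tau)$. Its graded piece of degree $1$ is
$$\big[\mathcal F_\tau\otimes(\mathcal H_\tau/\mathcal F_\tau)\longrightarrow\mathcal L\otimes\Omega_\tau\big]\otimes\mathcal W,$$
which is acyclic by (2.1). So the quotient by $\mathrm{Fil}^2$ is quasi-isomorphic to $\mathcal L\otimes\mathcal W$.

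The coefficient of $\bar e_1\otimes\bar e_2$ is read off by mapping $\mathcal K\otimes\wedge^\bullet\Omega_\tau$ to its degree zero term $\mathcal K$. The projection in step 1 kills $\mathrm{Fil}^2\wedge^2\mathcal H_\tau=\mathcal F_{1,\tau}\otimes\mathcal F_{2,\tau}$. Hence this coefficient depends only on the image of $x$ in $H^{s+1}(\mathcal Y,\mathcal L\otimes\mathcal W(-\partial))$. By §1.2, it depends only on the further image in $H^{s+1}(\mathcal Y,\mathcal L\otimes\mathcal W)$.

It therefore suffices to show that there is no nonzero square-integrable harmonic $(0,s+1)$-form with values in $\mathcal L\otimes\mathcal W$. Such a form would give unitary representations $\pi_\sigma$ with nonzero $\bar\partial$-cohomology in degrees $q_\sigma$, where $\sum q_\sigma=s+1$.

- At $\tau$, the bundle $\mathcal L$ is negative on a domain of dimension $4$. The Kodaira–Nakano identity gives $q_\tau=4$.
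- At $\sigma\in S\smallsetminus\{\tau\}$, a class with $q_\sigma=0$ would be a class of type $(1,0)$ in $H^1(\mathfrak{su}(2,2),K_\sigma;\pi_\sigma)$. This group vanishes for unitary representations, as the real rank is two [BW, V.3]. So $q_\sigma\geq1$.

Thus $\sum q_\sigma\geq s+3$, a contradiction. ∎

### 3.3. Schwartz forms

We use the exceptional isomorphism of [IP2]. The Hodge star makes $\tilde V=\wedge^2_E\mathbf V$ a skew-hermitian $B$-space of rank three, and $\mathrm{SU}(\mathbf V)$ is the simply connected cover of $\mathrm U_B(\tilde V)^0$. There is an orthogonal decomposition
$$\tilde V=V\oplus V_0,\qquad V=V_1\otimes_EV_2,\qquad V_0=\wedge^2V_1\oplus\wedge^2V_2.$$
Here $V$ is the space of [IP1, §2.2] for the pair $(B,\mathrm M_2(F))$, and $\mathrm U_B(V_0)^0=E^1$. The group $\mathrm{SU}(V_1)\times\mathrm{SU}(V_2)$ acts trivially on $V_0$.

The unitary group of each of these three spaces forms a dual pair with the norm one group $B^1$. Write $\Theta_{\tilde V}$, $\Theta_V$ and $\Theta_{V_0}$ for the theta kernels. For $H=\mathrm U_B(V)^0$ we use the splitting of [IP1]. On the simply connected groups the splittings are unique, so they are compatible with $\tilde V=V\oplus V_0$. We take all the data unramified at $P$.

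**The places $\sigma\in S$.** Here $\tilde V$ corresponds to a real quadratic space of signature $(4,2)$. Choose an orthonormal basis with $v_1,\dots,v_4$ positive and $v_5,v_6$ negative, such that $v_3,v_4$ span $V_0$.

In the Fock model $\mathbb C[z_1,\dots,z_6]$, the standard basis element $X_{a\mu}$ of the tangent space, with $a\le4<\mu$, acts by a linear combination of $z_az_\mu$ and $\partial_a\partial_\mu$. Let $\xi_{a\mu}$ be the dual basis, and put
$$\kappa_\mu=\sum_{a\le4}z_a\xi_{a\mu},\qquad\varphi_\sigma=\kappa_5\wedge\kappa_6\quad(\sigma\neq\tau),\qquad\varphi_\tau=\kappa_5\wedge\kappa_6\otimes\sum_{a\le4}z_av_a.$$
These are the forms of Kudla–Millson [KM] and Funke–Millson [FM]. They are invariant under $\mathrm{SO}(4)\times\mathrm{SO}(2)$ and have type $(1,1)$. They are closed: they do not involve $z_5$ or $z_6$, and every remaining term of the differential contains $\kappa_\mu\wedge\kappa_5\wedge\kappa_6=0$.

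The coefficient system of $\varphi_\tau$ is that of $\wedge^2\mathcal H_\tau$. For $\sigma\neq\tau$, we regard $\varphi_\sigma$ as a $\bar\partial$-closed $(0,1)$-form with values in $\Omega_\sigma$.

Let $\varphi^V_\sigma$ be the form $\kappa_5\wedge\kappa_6$ for $V$. For $\sigma\neq\tau$, the form $\varphi_\sigma$ restricts to $\varphi^V_\sigma$ on the symmetric space of $V$. The line $\wedge^2V_1$ is an isotropic line in $\mathbb Cv_3+\mathbb Cv_4$. So the component of $\varphi_\tau$ along it restricts to a nonzero multiple of $\varphi^V_\tau\cdot(z_3\pm iz_4)$.

Let $x_1,x_2$ be the coordinates on the two half planes attached to $V$. The coefficients of $dx_1\,d\bar x_2$ and $d\bar x_1\,dx_2$ in $\varphi^V_\sigma$ are nonzero multiples of the two polynomials $(z_1\pm iz_2)^2$.

**The places $\sigma\notin S$.** Here $B^1_\sigma$ is compact, and we let $\varphi_\sigma$ be the vacuum vector. It is holomorphic for one of the two invariant complex structures on the ball. We choose the CM type at $\sigma$ so that this is the complex structure of $\mathcal Y$. The vacuum has weight two under $\mathrm{SU}(V_2)$, so it defines a section of $\mathcal W_\sigma$. It is the product of the vacuum vectors for $V$ and $V_0$.

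**An auxiliary finite place.** Since $\Pi$ has no complex multiplication, there is a place $v\nmid2P\mathfrak N$, inert in $E$, with $a_v\neq0$. Then $\Pi_v$ remains irreducible on $B_v^1=\mathrm{SL}_2(F_v)$.

The binary quadratic form attached to $V_{0,v}$ is anisotropic, so its values omit a neighborhood of some $t\in F_v^\times$. Let $U_v$ be a large compact open subgroup of the upper unipotent group, and let $\chi$ be its character $b\mapsto\psi_v(tb)$, where $\psi$ is the additive character of the Weil representation. Then
$$\chi\text{ does not occur in the Weil representation of }V_{0,v}.\tag{3.1}$$

**Lemma 3.3.** *Let $\varphi'_\infty$ be one of the polynomials $(z_1\pm iz_2)^2$ at each place in $S$, and the vacuum at the other real places. There are $g\in B^1(\mathbb A)$ and a finite Schwartz function $\varphi^V_f$, spherical at $P$ and transforming by $\chi$ under $U_v$, such that $\Theta_V(g,\cdot\,;\varphi'_\infty\otimes\varphi^V_f)$ pairs nontrivially with $\Pi_B\boxtimes\Pi$ on $H(F)\backslash H(\mathbb A)$.*

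*Proof.* For $f\in\Pi_B$ and $f'\in\Pi_B\boxtimes\Pi$, consider
$$I(\varphi,f,f')=\int_{[B^1]}\int_{[H]}\Theta_V(g,h;\varphi)f(g)f'(h)\,dh\,dg.$$
By [IP1, Theorem 1], the theta lift of $\Pi_B$ to $\mathrm{GU}_B(V)^0$ is $\Pi_B\boxtimes\Pi$. So $I\neq0$. As $\Pi$ has no quadratic self-twist, $I$ is also invariant under the adelic group of pairs of similitudes with equal multiplier. We modify the vectors one place at a time, keeping $I$ nonzero.

At $\sigma\in S$, the restriction of $\Pi_\sigma\boxtimes\Pi_\sigma$ to $\mathrm{SO}(2,2)$ has two constituents. The similitudes exchange them, so $I$ is nonzero on both. One of them has the weights $\pm(2,-2)$ as its types of lowest degree, and the corresponding joint harmonics are $(z_1\pm iz_2)^2$. By [Ho2], $I$ is nonzero on these. At $\sigma\notin S$, the $B^1_\sigma$-invariants in the Fock model are generated by the vacuum.

At a place above $P$, the similitudes allow us to select the spherical constituent for $\mathrm{SL}_2$. Howe's theorem on unramified dual pairs [Ho1] then shows that $I$ is nonzero on the spherical vectors.

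At $v$, the functional gives a surjection from the Weil representation onto $\Pi_v^\vee$. The character $\chi$ occurs in $\Pi_v^\vee$, as the Kirillov model shows. Since $U_v$ is compact, we can take $\varphi_v$ in the $\chi$-eigenspace. ∎

### 3.4. The theta class

**Lemma 3.4.** *The space $N$ contains $\xi=e_1\otimes\bar e_2-\varepsilon\,\bar e_1\otimes e_2$ for some $\varepsilon\in\{\pm1\}$.*

*Proof.* Take the theta form on $H(F)\backslash H(\mathbb A)$ attached to the $\varphi^V_\sigma$ for $\sigma\in S$, the vacuum at the other real places, a finite Schwartz function $\varphi^V_f$, and $g\in B^1(\mathbb A)$. Project its coefficients to $\mathcal K$, keeping $dx_2$ at the places of $J_1$ and $dx_1$ at those of $J_2$. Push the result forward to $X_B\times X_{\mathrm M_2(F)}$, and let $\xi'$ be its component in $\mathbf D_1\otimes\mathbf D_2$.

The coefficient of $e_1\otimes\bar e_2$ in $\xi'$ is a pairing of the kind in Lemma 3.3. We choose $g$ and $\varphi_f^V$ by that lemma. After a Hecke translation away from $P$, we then have $\xi'\neq0$.

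The form has type $(1,1)$ at $\tau$, so $\xi'$ lies in the span of $e_1\otimes\bar e_2$ and $\bar e_1\otimes e_2$. The involution $w_\tau\times w_\tau$ is induced by an element of $\mathrm S(\mathrm O(2)\times\mathrm O(2))\subset H(F_\tau)$, which multiplies $\varphi^V_\tau$ by a sign. So $\xi'$ is an eigenvector of $w_\tau\otimes w_\tau$, and is a nonzero multiple of a vector $\xi$ as in the statement.

It remains to prove that $\xi'\in N$. By weak approximation, the components of the locally symmetric space of $H$ are represented by elements of $H(\mathbb A_f^P)$. Translation by such an element preserves the conditions on $\varphi^V_f$. So it suffices to treat the identity component.

Choose a Schwartz function $\varphi^0$ for $V_0$ which is $z_3\pm iz_4$ at $\tau$, the vacuum at the other real places, spherical at $P$, and nonzero and $U_v$-invariant at $v$. We can choose its remaining components so that $\Theta_{V_0}(g;\varphi^0)\neq0$. Indeed, in a Schrödinger model the translate by $g$ of the prescribed part is nonzero at some rational point. Concentrating the remaining components near that point makes the theta series tend to this value.

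Now consider, on a component of $\mathcal Y(\mathbb C)$, the form
$$\Xi=\Theta_{\tilde V}\Big(g,\cdot\,;\ \bigotimes_\sigma\varphi_\sigma\otimes\varphi^V_f\otimes\varphi^0_f\Big).$$
By §3.3, it is a closed form of degree $s+1$ in the Dolbeault resolution of $\mathcal E\otimes\wedge^\bullet\Omega_\tau$.

We claim that $\Xi$ is cuspidal. The space $V$ is a hyperbolic plane over $B$, and the only proper parabolic subgroup, up to conjugacy, is the stabilizer of an isotropic line in it. In the mixed model, the center of the unipotent radical acts through the reduced norm of a variable in $B$. As $B$ is a division algebra, only the value $0$ of this variable contributes to the constant term. So the constant term factors, $B^1(\mathbb A)$-equivariantly, through the Weil representation of $V_0$. Our Schwartz function transforms by $\chi$ under $U_v$, so the constant term vanishes by (3.1).

Thus $\Xi$ is rapidly decreasing. Extended by zero to the other components, it defines a class $x\in H_\tau^{s+1}(\mathcal Y,\mathcal E)$. On the corresponding component of $\mathcal X$, take for $h$ a flat trivialization of $\wedge^2\mathcal H_{1,\tau}$ tensored with the natural projection $\mathcal W\to\mathcal K$. Set $h=0$ elsewhere. By §3.3, steps 1 and 2 of §3.1 carry $\Xi$ to a nonzero multiple of $\Theta_{V_0}(g;\varphi^0)$ times the theta form on $H$. Hence $\xi'\in N$. ∎

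### 3.5. Proof of Proposition 3.1

We first work at the regular prime provided by (c). In the basis $e_i,\bar e_i$, write the matrix of $\phi_\tau$ on $\mathbf D_i$ as
$$\begin{pmatrix}t_i&*\\r_i&t_i'\end{pmatrix}.$$
By §2.3 we have $r_i\neq0$ and $t_i+t_i'=a$, where $a\neq0$ is the Hecke eigenvalue. By Lemma 3.2, an element of $N$ has the form
$$y=\alpha\,e_1\otimes e_2+\beta\,e_1\otimes\bar e_2+\beta'\,\bar e_1\otimes e_2.$$
The space $N$ is stable under $\phi_\tau\otimes\phi_\tau$, and hence under its inverse. Applying Lemma 3.2 to the two images of $y$ gives
$$\alpha r_1r_2+\beta r_1t_2'+\beta't_1'r_2=0,\qquad\alpha r_1r_2-\beta r_1t_2-\beta't_1r_2=0.$$
The difference of these equations is $a(\beta r_1+\beta'r_2)=0$. So $\beta$ determines $\beta'$, and then $\alpha$. By Lemma 3.4, we conclude that $N=\mathbb C\xi$.

Now we work at $p$, and write $\phi_i$ for $\phi_\tau$ on $\mathbf D_i$. Identify $\mathbf D_1$ with $\mathbf D_2$ by $e_1\mapsto e_2$ and $\bar e_1\mapsto\varepsilon\bar e_2$. Then $\xi$ is the alternating tensor, so
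$$(\phi_1\otimes\phi_2)\xi=\det(\phi_2)\,(\phi_1\phi_2^{-1}\otimes1)\xi.$$
Since the line $N$ is stable, $\phi_1\phi_2^{-1}$ is a scalar. Both $\phi_i$ have determinant $p$, so this scalar is $\pm1$. Comparing the lower left entries proves the proposition. ∎

## 4. Period relations

### 4.1. Proof of Theorem 3

We compute in $\mathbb C^\times$ modulo roots of unity. For $J\subset\Sigma_\infty$, let $\Gamma(J)$ be the coefficient of $\omega^J$ in $\big(\prod_{\tau\in J}\phi_\tau\big)\omega$ on the Hilbert modular variety. It is nonzero by Lemma 2.2.

Proposition 3.1 and Lemma 2.2(3) give $r_\tau(B,J)=r_\tau(\mathrm M_2(F),J)$ for every admissible $B$ and every $J\subset S_B\smallsetminus\{\tau\}$. So $\gamma(B)=\Gamma(S_B)$ by Lemma 2.2(1).

Let $S_B=J\sqcup J'$, and order $S_B$ so that $J$ comes first. In the product of Lemma 2.2(1), the factors indexed by $J$ multiply to $\Gamma(J)$. By Lemma 2.2(3), the remaining factors are those of $\Gamma(J')$ for the reverse ordering of $J'$. Hence
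$$\Gamma(S_B)=\Gamma(J)\Gamma(J').\tag{4.1}$$
Applying this to $\mathrm M_2(F)$, we get
$$\gamma(B)=\gamma(\mathrm M_2(F))/\Gamma(\Sigma_{B,\infty}).\tag{4.2}$$

We claim that there are constants $\gamma_\tau$ such that $\Gamma(\Sigma_{B,\infty})=\prod_{\tau\in\Sigma_{B,\infty}}\gamma_\tau$ for all admissible $B$. If $\mathfrak N\neq1$, every subset of $\Sigma_\infty$ is of the form $S_B$, and (4.1) proves the claim with $\gamma_\tau=\Gamma(\{\tau\})$. The same choice works if $d=2$.

Suppose that $\mathfrak N=1$ and $d\geq3$. The sets $\Sigma_{B,\infty}$ are then the sets of even cardinality. Let $\Sigma,\Sigma'$ be disjoint even sets, and let $J$ be the complement of their union. By (4.1),
$$\Gamma(\Sigma)\Gamma(\Sigma')\Gamma(J)=\Gamma(\Sigma_\infty)=\Gamma(\Sigma\cup\Sigma')\Gamma(J).$$
So $\Gamma$ is multiplicative on disjoint even sets. As in [IP1, §7.2], define
$$\gamma_\tau^2=\frac{\Gamma(\{\tau,\sigma\})\,\Gamma(\{\tau,\sigma'\})}{\Gamma(\{\sigma,\sigma'\})}$$
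for distinct $\tau,\sigma,\sigma'$. Multiplicativity shows that this does not depend on $\sigma$ and $\sigma'$. It follows that $\gamma_\tau\gamma_\sigma=\Gamma(\{\tau,\sigma\})$, which proves the claim.

By (4.2) and the claim, $\prod\gamma(B)^{n_B}$ is a root of unity for every balanced family. This is Theorem 3. ∎

### 4.2. Congruence numbers

**Proposition 4.1.** *Assume (a) and (b), and suppose that $\bar\rho$ is ramified at every prime dividing $\mathfrak N$. Then $\eta_B\sim\eta$ for every admissible $B$.*

*Proof.* We apply the Taylor–Wiles method in the minimal case. Let $\mathfrak m$ be the maximal ideal attached to $\bar\rho$ in the Hecke algebra away from $p\mathfrak N$, and put $M=H^s(X_B,\mathcal O)_\mathfrak m$.

Caraiani and Tamiozzo [CT, §7] prove the following for Hilbert and quaternionic Shimura varieties of any level. If $\bar\rho$ has non-solvable image, the mod $p$ cohomology localized at $\mathfrak m$ is concentrated in the middle degree and agrees with the compactly supported cohomology. So $M$ is free over $\mathcal O$, and its cup product is perfect.

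Every eigenform of level $\mathfrak N$ congruent to $\Pi$ is new at all primes dividing $\mathfrak N$, so it transfers to every admissible $B$. The Hecke algebra $\mathbb T$ acting faithfully on $M$ is therefore independent of $B$. It is a quotient of the ring $R$ of deformations of $\bar\rho$ with fixed determinant that are Fontaine–Laffaille at $p$, unipotent on inertia at $\mathfrak N$, and unramified elsewhere.

These local conditions are smooth. Since $p\geq7$ and the image is non-solvable, there is an integer $r$ with the following property [Fu]. For every $n$ there is a set $Q$ of $r$ Taylor–Wiles primes of norm $1$ modulo $p^n$ such that the enlarged deformation ring $R_Q$ has $r$ generators over $\mathcal O$.

Let $M_Q$ be the corresponding localized cohomology, and $\Delta_Q$ the $p$-group of diamond operators. The orbifold stabilizers have order prime to $p$, and the cohomology lies in one degree. So $M_Q$ is free over $\mathcal O[\Delta_Q]$, with coinvariants $M$. These are the hypotheses of Diamond's criterion [Di, Theorem 2.1], which shows that $M$ is free over $R$. Hence $R=\mathbb T$.

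Let $\mathfrak a$ be the kernel of the homomorphism $\mathbb T\to\mathcal O$ defined by $\Pi$. Freeness gives $T_B=M[\mathfrak a]=\mathrm{Ann}(\mathfrak a)M$. The Hecke operators are self-adjoint, so the cup product identifies the dual of $T_B$ with $M/\mathfrak aM$. The values of the cup product on $T_B$ therefore generate the image of $\mathrm{Ann}(\mathfrak a)$ in $\mathcal O$. This ideal does not depend on $B$. ∎

### 4.3. Proof of Theorem 1

Let $(n_B)$ be balanced, and put $z=\prod_B(Q_\infty(B)/\eta_B)^{n_B}$. By Theorem 3 and Proposition 1.1, $\iota(z)$ has valuation zero.

The hypotheses depend only on the restriction of $\iota$ to $\overline{\mathbb Q}$, so the same holds for every extension of this restriction to an isomorphism $\mathbb C\simeq\overline{\mathbb Q}_p$. A transcendental number takes different valuations under different extensions. Hence $z$ is algebraic, and $z\sim1$. By (1.3),
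$$\prod_B(q_B/\eta_B)^{n_B}\sim1.$$

It follows that $(1,\mathbf 1_{\Sigma_{B,\infty}})\mapsto q_B/\eta_B$ defines a homomorphism from a subgroup of $\mathbb Z\oplus\mathbb Z^{\Sigma_\infty}$ to $\mathbb C^\times/\!\sim$. The target is divisible, so the homomorphism extends to the whole group. It sends $(1,0)$ to $\Lambda/\eta$. Let $c_\tau^{-1}$ be the image of the basis vector indexed by $\tau$. This proves the first assertion, and the second is Proposition 4.1. ∎

**Remark 3.** Let $\boldsymbol\alpha(B_1,B_2)$ be the theta constant of [IP1, Conjecture D], in the setting where it is defined there. The Rallis inner product formula of [IP1, §7.2] reads $|\boldsymbol\alpha|^2q_{B_1}q_{B_2}\sim\Lambda\,q_{B_1B_2}$. Under all the hypotheses of Theorem 1, we conclude that $|\boldsymbol\alpha|^2\sim1$ whenever $B_1$ and $B_2$ have no ramified real place in common.

### 4.4. Proof of Theorem 2

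Hypothesis (c) holds by Remark 1, so Theorem 1 applies. As $\mathfrak N\neq1$, there is a totally definite admissible algebra $B'$, and an admissible algebra $B$ with $S_B=\{\tau\}$. By the definitions, $q_{B'}\sim\eta_{B'}$. Theorem 1 therefore gives
$$\Lambda\sim\eta\prod_\sigma c_\sigma,\qquad c_\tau\sim q_B/\eta_B.$$

By Faltings' isogeny theorem, $A$ is a quotient of the Jacobian of the curve $X_B$. This gives an isomorphism $u$ from $H^1(A)$ onto the $\Pi$-part of $H^1(X_B)$, in all realizations. Since $A[p]$ is absolutely irreducible, we can scale $u$ by a rational number so that it identifies the $p$-adic étale lattices. It then multiplies the cup product by a rational number of valuation $\operatorname{ord}_p\eta_B$.

By Fontaine–Laffaille theory, $u$ also identifies the de Rham lattices, so $u(\omega_A)$ is primitive. Taking it as $\omega_B$ and using (1.3), we obtain
$$q_B\sim\frac{\eta_B}{(2\pi i)^2}\int_{A\otimes_\tau\mathbb C}\omega_A\wedge\bar\omega_A.$$
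This gives the formula for $c_\tau$. ∎
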